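\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Dc}{\mathcal D}
\newcommand{\MM}{\mathcal M}
\newcommand{\NL}{\operatorname{NL}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{question}{Question}

\title{Complete families of polarized K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\baselineskip=16pt

\begin{abstract}
The moduli space of K3 surfaces with an ample polarization of degree $2d$ is the complement of a Noether-Lefschetz divisor, the discriminant, in a locally symmetric variety. We show that it contains a complete subvariety of dimension $6$ for all large $d$, and one of dimension $7$ for a set of degrees of density one. We also prove that the discriminant has negative self-intersection when $d\geq 133^2$. It follows that in these degrees, for all but finitely many primes $p$, any finite set of polarized K3 surfaces over $\overline{\F}_p$ lies on a complete curve in the moduli space.
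\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Moduli of K3 surfaces}

A \emph{polarized K3 surface of degree $2d$} is a K3 surface together with a primitive ample class of self-intersection $2d$. These form a separated Deligne--Mumford stack $\MM_{2d}$ of finite type over $\Z$, see \cite{Riz06}. Over an algebraically closed field, we write $M_{2d}$ for its coarse moduli space. It has dimension $19$.

Over the complex numbers, $M_{2d}$ is described by periods. Let
$$
\Lambda=U^{3}\oplus E_8(-1)^{2}
$$
be the K3 lattice, and let $h\in\Lambda$ be primitive with $h^2=2d$. Such a vector is unique up to isometries of $\Lambda$. Put $\Lambda_d=h^\perp$, and let $\Dc$ be one of the two connected components of
$$
\{[z]\in\mathbb P(\Lambda_d\otimes\C) : z^2=0,\ z\cdot\bar z>0\}\, .
$$
The group $\Gamma_d$ of isometries of $\Lambda$ that fix $h$ and preserve $\Dc$ has a quasi-projective quotient $F_{2d}=\Gamma_d\backslash\Dc$. A \emph{root} is a vector of square $-2$. The \emph{discriminant} $\Delta_{2d}\subset F_{2d}$ is the image of the hyperplanes $r^\perp$, where $r$ runs over the roots of $\Lambda_d$. By the Torelli theorem and the surjectivity of the period map,
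\begin{equation}\label{eqn: periods}
M_{2d}=F_{2d}\smallsetminus\Delta_{2d}\, .
\end{equation}
We refer to \cite[Chapters 5--7]{Huy16} for these facts.

\subsection{Complete families}

The dimension of the largest complete subvariety measures how far a moduli space is from being affine. For complex principally polarized abelian varieties, it was bounded in \cite{KS03} and determined in \cite{GMST24}. For $F_{2d}$, it equals $17$ by a theorem of van der Geer and Katsura \cite{vdGK05}. However, their subvarieties are allowed to meet the discriminant, where the polarization stops being ample.

Much less is known about $M_{2d}$, whose complete subvarieties correspond to smooth projective families of K3 surfaces over a projective base. These families were studied by Borcherds, Katzarkov, Pantev and Shepherd-Barron \cite{BKPS98}. They proved that a complete family with constant Picard number is isotrivial, and they used Kummer surfaces to construct a non-isotrivial family over a curve. In degree $2$ there is no such family, because $M_2$ is the affine variety of smooth plane sextics. To our knowledge, no complete subvariety of dimension greater than $1$ has been exhibited in any degree.

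\begin{thm}\label{thm: complete}
The following holds over the complex numbers.
\begin{enumerate}
\item[a)] If $d\geq 3\cdot 10^7$, then $M_{2d}$ contains a projective subvariety of dimension $6$.
\item[b)] The set of $d$ for which $M_{2d}$ contains a projective subvariety of dimension $7$ has density one, and it includes all even $d\geq 3\cdot 10^7$.
\end{enumerate}
\end{thm}

In particular, $M_{2d}$ is quasi-affine for only finitely many $d$.

\subsection{Noether-Lefschetz loci that miss the discriminant}

If $T\subset\Lambda_d$ is a primitive sublattice of signature $(2,n)$, the image of $\Dc\cap\mathbb P(T\otimes\C)$ is a closed subvariety
$$
\NL_T\subset F_{2d}
$$
of dimension $n$, which we call a \emph{Noether-Lefschetz locus}. The subvarieties in Theorem \ref{thm: complete} are linear sections of the following loci.

\begin{thm}\label{thm: NL}
In the degrees of Theorem \ref{thm: complete} a) and b), there is a Noether-Lefschetz locus of dimension $8$ and $9$, respectively, which is disjoint from $\Delta_{2d}$. For every $d$, all the Noether-Lefschetz loci of dimension at least $10$ meet $\Delta_{2d}$.
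\end{thm}

For even $d$, the lattice that we use is the transcendental lattice of certain K3 covers of Enriques surfaces, compare \cite{Oha07}. The main point is to find a class of prescribed degree that remains a polarization on the whole locus.

\subsection{The self-intersection of the discriminant}The families above consist of surfaces with large Picard number. In order to move away from special loci, we study the discriminant itself. Let $\Gamma\subset\Gamma_d$ be a neat subgroup of finite index, and let
$$
F=\Gamma\backslash\Dc\, ,\qquad \Delta=\Delta_1+\ldots+\Delta_l\subset F
$$
be the corresponding smooth cover of $F_{2d}$ and the reduced preimage of the discriminant, written as a sum of prime divisors. The tautological line bundle on $\Dc$ descends to the Hodge bundle $\mathbb L$, with first Chern class $\lambda$. The boundary of the Baily--Borel compactification has dimension $1$, so two divisors on $F$ have a well defined intersection number against $\lambda^{17}$; see Section \ref{section: 2}.

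\begin{thm}\label{thm: negative}
For every $d$ and every component $\Delta_i$,
$$
\Delta\cdot\Delta_i\cdot\lambda^{17}<\left(\frac{133}{\sqrt d}-1\right)\Delta_i\cdot\lambda^{18}\, .
$$
\end{thm}

The term $-1$ comes from the normal bundle of $\Delta_i$. The other term accounts for the Noether-Lefschetz cycles along which two branches of $\Delta$ cross. Their degrees are Fourier coefficients of an Eisenstein series \cite{Kud03, BKn03}. Volumes of $(-2)$-divisors were used in a similar spirit by Ma \cite{Ma17} to bound reflective modular forms.

\begin{cor}\label{cor: functions}
If $d\geq 133^2$, every regular function on the complex variety $M_{2d}$ is constant.
\end{cor}

\subsection{Complete curves in positive characteristic}

For $g\geq 3$, the moduli space of smooth curves of genus $g$ contains a complete curve through any finite set of points, because its Satake boundary has codimension $2$. This argument does not apply to $M_{2d}$, since the discriminant is a divisor. Over $\overline{\F}_p$, we combine Theorem \ref{thm: negative} with Artin's contraction theorem \cite{Art62} and reach the same conclusion.

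\begin{thm}\label{thm: curves}
Let $d\geq 133^2$. For all but finitely many primes $p$, every finite set of points of $M_{2d}$ over $\overline{\F}_p$ is contained in an irreducible complete curve.
\end{thm}

\subsection{Open questions}

We do not determine the maximal dimension of a complete subvariety of $M_{2d}$. For almost all $d$, it lies between $7$ and $17$, and Theorem \ref{thm: NL} shows that our construction cannot be applied to larger Noether-Lefschetz loci. The bounds on $d$ are not optimized. The proof of Theorem \ref{thm: curves} does not work in characteristic $0$, where Artin's theorem fails.

\begin{question}
For large $d$, does the general point of the complex variety $M_{2d}$ lie on a complete curve?
\end{question}

\subsection{Plan of the paper}

Section \ref{section: 2} collects what we need about linear sections of the Baily--Borel compactification. Theorems \ref{thm: complete} and \ref{thm: NL} are proved in Section \ref{section: 3}. In Section \ref{section: 4}, we prove Theorem \ref{thm: negative}, assuming a bound on local densities which is postponed to Section \ref{section: 6}. Corollary \ref{cor: functions} and Theorem \ref{thm: curves} are deduced in Section \ref{section: 5}.

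If $L$ is a lattice, $L^\vee$ is its dual and $L(q)$ is the same group with the form multiplied by $q$. The ground field is $\C$ unless we say otherwise.

\section{Linear sections}\label{section: 2}

By \cite{BB66}, $F_{2d}$ and $F$ have projective compactifications $\overline F_{2d}$ and $\overline F$ whose boundaries have dimension $1$. Some power $\mathbb L^{m}$ extends to a very ample line bundle on $\overline F$. For a closed subvariety $Y\subset F$ of dimension $n$, we write
$$
\deg Y=Y\cdot\lambda^{n}
$$
for the degree of its closure divided by $m^n$. If $Y$ is itself an arithmetic quotient, this is its volume with respect to the Chern form of $\mathbb L$, by \cite{Mum77}.

The intersection of $\overline F$ with $17$ general hyperplanes is a smooth projective surface $S$ contained in $F$. For divisors $D,D'$ on $F$, we set
$$
D\cdot D'\cdot\lambda^{17}=m^{-17}\,\big(D|_S\cdot D'|_S\big)\, .
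$$
We will need surfaces through prescribed points, also in positive characteristic.

\begin{lem}\label{lem: surfaces}
Let $\overline X\subset\mathbb P^N$ be an integral projective variety of dimension $19$ over an algebraically closed field, and let $X\subset\overline X$ be a smooth open subset whose complement has dimension at most $1$. Let $D=D_1+\ldots+D_l$ be a sum of distinct prime divisors on $X$. Suppose that $17$ hyperplanes cut out a smooth surface $S\subset X$ on $\overline X$, and that
$$
D|_S\cdot D_i|_S<0\quad\text{for all } i\, .
$$
Then any finite set $P\subset X\smallsetminus D$ lies on a smooth irreducible projective surface $S'\subset X$ such that the components of $S'\cap D$ have a negative definite intersection matrix.
\end{lem}

\begin{proof}
For large $t$, the forms of degree $t$ that vanish on $P$ define an immersion of $\overline X\smallsetminus P$, and they span the cotangent space at each point of $P$. Let $S'$ be the zero scheme of $17$ general such forms. It misses $\overline X\smallsetminus X$. By the Bertini theorems \cite[Th\'eor\`eme 6.3]{Jou83}, it is smooth and irreducible, and the divisors $C_i=D_i|_{S'}$ are supported on distinct irreducible curves.

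Now consider all the $17$-tuples of forms of degree $t$ whose zero scheme on $\overline X$ has dimension $2$ and lies in $X$. They form an open subset of an affine space. Since $X$ is smooth, the family of zero schemes over this subset is flat and proper. It contains $S'$, and also the scheme defined by the $t$-th powers of the equations of $S$. Therefore, with $C=C_1+\ldots+C_l$,
$$
C\cdot C_i=t^{17}\,\big(D|_S\cdot D_i|_S\big)<0\, .
$$
If the real numbers $x_i$ are not all zero, we obtain
\[
\Big(\sum_i x_iC_i\Big)^2=\sum_i x_i^2\,(C\cdot C_i)-\sum_{i<j}(x_i-x_j)^2\,(C_i\cdot C_j)<0\, .\qedhere
\]
\end{proof}

\section{The loci \texorpdfstring{$\NL_T$}{NL T}}\label{section: 3}

\subsection{Choosing the polarization}

If $\NL_T$ has positive dimension and misses the discriminant, then $T$ has no roots. This is not sufficient, because a root of $\Lambda_d$ outside $T$ can also cut a divisor on $\NL_T$. We fix $T$ first, and choose $h$ so that this does not happen.

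\begin{prop}\label{prop: polarization}
Let $T\subset\Lambda$ be a primitive sublattice of signature $(2,n)$ without roots. Suppose that
$$
T^\perp=U(q)\oplus K\, ,
$$
where $K$ is negative definite of rank $\kappa\geq 7$. Let $s$ be the number of pairs $\pm y$ in
$$
\Sigma=\{y\in K^\vee : -2\leq y^2<0\}\, ,
$$
and let $a>s$ be a prime that does not divide $2q\det K$. Assume that $d>q^2a^2$ and that $d\equiv w_0^2/2 \pmod q$ for some $w_0\in K$. Then there is a primitive $h\in T^\perp$ with $h^2=2d$ for which $\NL_T$ is disjoint from $\Delta_{2d}$.
\end{prop}

\begin{proof}
We first find $w\in K$ such that
\begin{equation}\label{eqn: w}
w^2/2\equiv d\pmod{qa}\, ,\qquad w\notin aK\, ,\qquad y\cdot w\not\equiv 0\pmod a\ \text{ for all }y\in\Sigma\, .
\end{equation}
No $y\in\Sigma$ lies in $aK^\vee$. Indeed, if $y=ay'$, then $y',2y',\ldots,ay'$ would give more than $s$ pairs. Hence the last two conditions hold on the complement of at most $a-1$ hyperplanes of $K/aK\cong\F_a^{\kappa}$.

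By the evaluation of Gauss sums, the number of times that a quadratic form of rank $\rho$ on $\F_a^j$ takes a given value differs from $a^{j-1}$ by at most $a^{j-\rho/2}$. Our form has rank $\kappa$ on $K/aK$, and rank at least $\kappa-2$ on a hyperplane. The number of solutions of $w^2/2\equiv d\pmod a$ outside the hyperplanes is thus at least
$$
a^{\kappa-1}-a^{\kappa/2}-(a-1)\big(a^{\kappa-2}+a^{\kappa/2}\big)=a^{\kappa-2}-a^{\kappa/2+1}>0\, .
$$
We lift one of them to a vector $w\equiv w_0\pmod{qK}$, and \eqref{eqn: w} follows.

Let $e,f$ be the basis of $U(q)$ with $e^2=f^2=0$ and $e\cdot f=q$. Define
$$
h=ae+bf+w\, ,\qquad\text{where}\quad b=\frac{d-w^2/2}{qa}\in\Z\, .
$$
Then $h^2=2d$. The vector $h$ is primitive, since $a$ is prime and $w\notin aK$.

Suppose that $\NL_T$ meets the discriminant. Then there are a positive definite plane $\Pi\subset T\otimes\R$ and a root $r\in\Lambda$ orthogonal to both $\Pi$ and $h$. The space $\Pi^\perp\subset\Lambda\otimes\R$ has signature $(1,19)$ and contains $r$, $h$ and $f$. The vector
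$$
r-\frac{r\cdot f}{qa}\,h
$$
is orthogonal to the isotropic vector $f$, so its square is at most $0$. This means that
$$
(r\cdot f)^2\,d\leq q^2a^2\, ,
$$
and therefore $r\cdot f=0$. We can then write
$$
r=r_T+y+\beta f\, ,\qquad r_T\in T\otimes\Q\, ,\quad y\in K^\vee\, ,\quad q\beta=r\cdot e\in\Z\, .
$$
We have $r_T^2\leq 0$ because $r_T$ is orthogonal to $\Pi$. Since $r_T^2+y^2=-2$, either $y=0$ or $y\in\Sigma$. The equation
$$
0=r\cdot h=a(q\beta)+y\cdot w
$$
and \eqref{eqn: w} exclude the second option. Hence $y=0$ and $\beta=0$. Thus $r$ lies in $\Lambda\cap(T\otimes\Q)=T$, which has no roots. This is a contradiction.
\end{proof}

\subsection{Lattices without roots}

Let $q\geq 2$, and let $M$ be $U$ or $E_8(-1)$. There is an endomorphism $\phi$ of $M$ which multiplies the form by $q-1$. For $U$, we multiply one of the isotropic basis vectors by $q-1$. For $E_8$, we multiply by an integral octonion of norm $q-1$. When $q=2$, we take $\phi$ to be the identity. The adjoint $\phi^*$ preserves $M$, because $M$ is unimodular. The sublattices
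$$
\{(x,\phi x) : x\in M\}\qquad\text{and}\qquad\{(-\phi^*x,x) : x\in M\}
$$
of $M\oplus M$ are orthogonal complements of each other, and both are isometric to $M(q)$.

For $k\geq 1$, the vectors $(1,k)$ and $(1,-k)$ span orthogonal complements in $U$. Applying these constructions to the summands $U^2$, $E_8(-1)^2$ and $U$ of $\Lambda$, we obtain a primitive sublattice of signature $(2,9)$,
\begin{equation}\label{eqn: Tqk}
T_{q,k}\cong U(q)\oplus E_8(-q)\oplus\langle 2k\rangle\, ,\qquad T_{q,k}^\perp\cong U(q)\oplus E_8(-q)\oplus\langle -2k\rangle\, .
\end{equation}

\begin{lem}\label{lem: dimension 9}
Let $q\geq 2$. If $d$ is large enough in terms of $q$, and $d$ is not the square of a unit modulo $q$, then there is a Noether-Lefschetz locus of dimension $9$ disjoint from $\Delta_{2d}$.
\end{lem}

\begin{proof}
Choose $1\leq k\leq q$ with $k\equiv -d\pmod q$. A root of $T_{q,k}$ would give a solution of $kx^2\equiv-1$, that is, of $dx^2\equiv 1\pmod q$. So $T_{q,k}$ has no roots. A generator $w_0$ of $\langle-2k\rangle$ satisfies $w_0^2/2\equiv d\pmod q$. There are finitely many values of $k$, so Proposition \ref{prop: polarization} applies for all large $d$.
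\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: NL}]
The integers that are squares of units modulo each of the first $j$ primes have density at most $2^{-j}$. By Lemma \ref{lem: dimension 9}, a locus of dimension $9$ exists for a set of degrees of density one.

For the explicit bounds, we take $q=k=2$. All squares in $T_{2,2}$ are divisible by $4$, so it has no roots. If $d$ is even, we use
$$
T=T_{2,2}\, ,\qquad K=E_8(-2)\oplus\langle-4\rangle\, ,\qquad w_0=0\, .
$$
If $d$ is odd, we pick a root $\alpha\in E_8(-1)$, and let $T$ be the orthogonal complement of $(\alpha,\alpha)$ in $T_{2,2}$. It has signature $(2,8)$. In this case $T^\perp=U(2)\oplus K$, where $K$ contains $E_8(-2)\oplus\langle-4\rangle^2$ with finite index. The vector $w_0=(\alpha,0)$ lies in $K$, and $w_0^2/2=-1\equiv d\pmod 2$.

In both cases, $\det K$ is a power of $2$ up to sign, and $K^\vee$ embeds in $E_8(-\frac12)\oplus\langle-\frac14\rangle^2$. An element of $\Sigma$ therefore gives a non-zero $(x,u,v)\in E_8\oplus\Z^2$ with
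$$
2x^2+u^2+v^2\leq 8\, .
$$
The lattice $E_8$ has $240$ vectors of square $2$ and $2160$ of square $4$, so
$$
2s\leq 24+240\cdot 13+2160=5304\, .
$$
We can apply Proposition \ref{prop: polarization} with the prime $a=2657$, for which $4a^2<3\cdot 10^7$.

It remains to treat a primitive sublattice $T\subset\Lambda_d$ of signature $(2,n)$ with $n\geq 10$. Its orthogonal complement in $\Lambda$ has rank at most $10$, so $T^\vee/T$ is generated by $10$ elements. Hence $T\otimes\Z_p$ has an even unimodular summand of rank at least $2$, for every prime $p$. On this summand, the form $x^2/2$ represents $-1$ modulo $p$, and so it represents $-1$ over $\Z_p$ by Hensel's lemma. An indefinite lattice of rank at least $4$ represents every non-zero integer that it represents locally \cite[Chapter 9, Theorem 1.5]{Cas78}. Thus $T$ contains a root $r$. The lattice $T\cap r^\perp$ has signature $(2,n-1)$, so $r^\perp$ meets $\Dc\cap\mathbb P(T\otimes\C)$.
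\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: complete}]
Let $\NL_T$ be a locus of dimension $n=8$ or $9$ that is disjoint from $\Delta_{2d}$. Its closure in $\overline F_{2d}$ meets the boundary in dimension at most $1$. The intersection of this closure with two general hyperplanes is therefore a projective variety of dimension $n-2$ contained in $\NL_T$. By \eqref{eqn: periods}, it lies in $M_{2d}$.
\end{proof}

\section{Intersection properties of the discriminant}\label{section: 4}

\subsection{Degrees of Noether-Lefschetz divisors}

Let $L$ be an even lattice of signature $(2,18)$ with period domain $\Dc_L$. Let $Y$ be the quotient of $\Dc_L$ by a neat group of isometries of finite index which acts trivially on $L^\vee/L$. For $\gamma\in L^\vee/L$ and a positive $\nu\in-\gamma^2/2+\Z$, the locally finite sum
$$
\sum_{x\in\gamma+L,\ x^2=-2\nu}x^\perp
$$
descends to a divisor $H(\gamma,\nu)$ on $Y$. When $2\gamma=0$, both $x$ and $-x$ are counted. The \emph{local density} at a prime $p$ is
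$$
\mu_p(\gamma,\nu)=\lim_{j\to\infty}p^{-19j}\,\#\left\{x\in(\gamma+L)/p^jL \ :\ x^2/2+\nu\equiv 0 \pmod{p^j}\right\}.
$$
By \cite{Kud03, BKn03}, the numbers $-\deg H(\gamma,\nu)/\deg Y$ are the Fourier coefficients of the normalized Eisenstein series of weight $10$ attached to $L$. These coefficients are computed in \cite{BKs01}. The result is Siegel's formula
\begin{equation}\label{eqn: Siegel}
\frac{\deg H(\gamma,\nu)}{\deg Y}=\frac{(2\pi)^{10}\,\nu^9}{9!\,\sqrt{|L^\vee/L|}}\ \prod_p\mu_p(\gamma,\nu)\, .
\end{equation}
For example, if $L$ is unimodular and $\nu=1$, the right hand side is $264$, in agreement with $E_{10}=1-264q-\ldots$

Suppose that $L^\vee/L$ is generated by two elements. We show in Proposition \ref{prop: densities} that the product in \eqref{eqn: Siegel} is then at most $\zeta(7)/\zeta(8)<1.005$. Since $(2\pi)^{10}/9!=264\,\zeta(10)<264.3$, we obtain
\begin{equation}\label{eqn: bound}
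\frac{\deg H(\gamma,\nu)}{\deg Y}<\frac{266\,\nu^9}{\sqrt{|L^\vee/L|}}\, .
\end{equation}

\subsection{Restricting the discriminant to one of its components}

Let $r\in\Lambda_d$ be a root whose hyperplane maps onto $\Delta_i$, and put $L=\Lambda_d\cap r^\perp$. As $\Gamma$ is neat, none of its elements sends $r$ to $-r$. Hence the stabilizer $\Gamma_r$ of the hyperplane fixes both $r$ and $h$, and so it acts trivially on $L^\vee/L$. The morphism
$$
\iota : Y=\Gamma_r\backslash\Dc_L\longrightarrow F
$$
is the normalization of $\Delta_i$.

The lattice $L$ is the orthogonal complement of $\Z h\oplus\Z r$ in the unimodular lattice $\Lambda$. In particular, $L^\vee/L$ is generated by two elements. Since $h$ is primitive and $r^2=-2$, the index of $\Z h\oplus\Z r$ in its saturation is $1$ or $2$. This gives two cases.
\begin{itemize}
\item[(I)] The index is $1$, and $|L^\vee/L|=4d$. The vectors $r'\in\Lambda_d$ with $r\cdot r'=1$ form a coset of $L$. Their projections $r'+r/2$ form a class $\gamma\in L^\vee/L$.
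\item[(II)] The index is $2$, and $|L^\vee/L|=d$. Here $(h+r)/2\in\Lambda$, so $r\cdot r'$ is even for all $r'\in\Lambda_d$.
\end{itemize}

\begin{lem}\label{lem: restriction}
There is an isomorphism $\iota^*\mathcal O_F(\Delta)\cong\iota^*\mathbb L^{-1}\otimes\mathcal O_Y(E)$, where
$$
E=\begin{cases}\frac12H(0,1)+H(\gamma,\frac34)&\text{in case {\rm (I)},}\\[2pt] \frac12H(0,1)&\text{in case {\rm (II)}.}\end{cases}
$$
\end{lem}

\begin{proof}
The pullback of $\Delta$ to $\Dc$ is the sum of the hyperplanes $r'^\perp$ over the pairs of roots $\pm r'$. The linear form $z\mapsto z\cdot r$ is a $\Gamma_r$-invariant section of $\mathbb L^{-1}$ with divisor $r^\perp$. Thus the pair $\pm r$ contributes the normal bundle $\iota^*\mathbb L^{-1}$.

Any other hyperplane $r'^\perp$ meets $\Dc_L$ exactly when $r$ and $r'$ span a negative definite lattice, that is, when $r\cdot r'\in\{0,\pm1\}$. The intersection is then transverse. The roots with $r\cdot r'=0$ are the roots of $L$, and their pairs contribute $\frac12H(0,1)$. Each of the remaining pairs has one member with $r\cdot r'=1$. These exist only in case (I), where $r'\mapsto r'+r/2$ identifies them with the vectors of square $-\frac32$ in $\gamma+L$. They contribute $H(\gamma,\frac34)$.
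\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: negative}]
Let $S\subset F$ be a general linear section as in Section \ref{section: 2}. We take degrees in Lemma \ref{lem: restriction} on the complete curve $\iota^{-1}(S)$, and find
$$
\Delta\cdot\Delta_i\cdot\lambda^{17}=\deg E-\deg Y\, ,\qquad \deg Y=\Delta_i\cdot\lambda^{18}\, .
$$
By \eqref{eqn: bound}, the ratio $\deg E/\deg Y$ is less than
$$
\left(\frac12+\Big(\frac34\Big)^9\right)\frac{266}{\sqrt{4d}}<\frac{77}{\sqrt d}
$$
in case (I), and less than $133/\sqrt d$ in case (II).
\end{proof}

\section{Regular functions and complete curves}\label{section: 5}

In this section, $d\geq 133^2$. By Theorem \ref{thm: negative}, the triple $(\overline F,F,\Delta)$ satisfies the hypotheses of Lemma \ref{lem: surfaces}. The variety $V=F\smallsetminus\Delta$ is a finite \'etale cover of the stack $\MM_{2d}\otimes\C$.

\begin{proof}[Proof of Corollary \ref{cor: functions}]
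It is enough to treat a regular function $g$ on $V$. Given two points of $V$, let $S'$ be a surface through them as in Lemma \ref{lem: surfaces}. Suppose that $g|_{S'}$ is not constant. Its divisor of poles $B$ is non-zero and supported on $S'\cap\Delta$, so $B^2<0$. But $B$ is linearly equivalent to the divisor of zeros, with which it has no common component, so $B^2\geq 0$. This contradiction shows that $g$ takes the same value at both points.
\end{proof}

For Theorem \ref{thm: curves}, we use the following result of Artin.

\begin{thm}[\protect{\cite[Theorem 2.9]{Art62}}]\label{thm: Artin}
Let $S$ be a smooth projective surface over $\overline{\F}_p$, and let $C\subset S$ be a curve whose components have a negative definite intersection matrix. Then there is a birational morphism $c:S\to S_0$ onto a normal projective surface such that $c(C)$ is finite and $c$ restricts to an isomorphism $S\smallsetminus C\cong S_0\smallsetminus c(C)$.
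\end{thm}

\begin{proof}[Proof of Theorem \ref{thm: curves}]
Fix a general linear section $S\subset F$. Choose a finitely generated ring $R\subset\C$ and flat models over $R$ of
$$
S\subset F\subset\overline F\subset\mathbb P^N\, ,\qquad \Delta_1,\ldots,\Delta_l\, ,\qquad V\longrightarrow\MM_{2d}\, .
$$
After inverting an element of $R$, the following holds on every geometric fiber:
\begin{itemize}
\item $\overline F$ is integral of dimension $19$, $F$ is smooth, and $\dim(\overline F\smallsetminus F)\leq 1$;
\item the $\Delta_i$ are distinct prime divisors on $F$;
\item $S$ is a smooth projective surface in $F$, cut out on $\overline F$ by $17$ hyperplanes;
\item the morphism $V\to\MM_{2d}$ is finite and surjective.
\end{itemize}
The numbers $\Delta|_S\cdot\Delta_i|_S$ are the same on all fibers, so they are negative. For all but finitely many $p$, there is a homomorphism $R\to\overline{\F}_p$. We work on the corresponding fiber.

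Lift the given points of $M_{2d}$ to a finite set $P\subset V$. Lemma \ref{lem: surfaces} provides a surface $S'\supset P$ on which the curve $C=S'\cap\Delta$ is negative definite. Let $c:S'\to S_0$ be its contraction, as in Theorem \ref{thm: Artin}. The finite sets $c(P)$ and $c(C)$ are disjoint. By Bertini's theorem, a general hypersurface section of $S_0$ of large degree through $c(P)$ is an irreducible curve that misses $c(C)$. It is a complete curve in
$$
S_0\smallsetminus c(C)\cong S'\smallsetminus C\subset V\, .
$$
Its image in $M_{2d}$ is an irreducible complete curve through the given points.
\end{proof}

\section{Density computations}\label{section: 6}

We prove the estimate that was used in \eqref{eqn: bound}.

\begin{prop}\label{prop: densities}
Let $L$ be an even lattice of rank $20$ such that $L^\vee/L$ is generated by two elements. For all $\gamma$ and $\nu$,
$$
\prod_p\mu_p(\gamma,\nu)\leq\frac{\zeta(7)}{\zeta(8)}\, .
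$$
\end{prop}

\begin{proof}
The unimodular part of a Jordan decomposition of $L\otimes\Z_p$ is even and has rank at least $18$. An even unimodular $\Z_p$-lattice of rank at least $3$ splits off a hyperbolic plane, so
$$
L\otimes\Z_p\cong(U\otimes\Z_p)^8\oplus L'\, .
$$
The class $\gamma$ is represented in the dual of $L'$.

We detect the congruence in the definition of $\mu_p$ with additive characters, and group these by their order. Then the expression inside the limit equals
$$
\sum_{i=0}^{j}\ \sum_{u\in(\Z/p^i)^\times}G(u,p^i)\, ,
$$
where $G(u,p^i)$ is the average of
$$
\exp\left(2\pi\sqrt{-1}\ \frac{u\,(x^2/2+\nu)}{p^i}\right)
$$
over $x\in(\gamma+L)/p^iL$. The average factors along the decomposition above. Each hyperbolic plane contributes the average of $\exp(2\pi\sqrt{-1}\,ux_1x_2/p^i)$ over $(\Z/p^i)^2$, which is $p^{-i}$. The remaining factor has absolute value at most $1$. Hence $|G(u,p^i)|\leq p^{-8i}$, and
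$$
\prod_p\mu_p(\gamma,\nu)\leq\prod_p\ \sum_{i\geq 0}\frac{\varphi(p^i)}{p^{8i}}=\sum_{n\geq 1}\frac{\varphi(n)}{n^8}=\frac{\zeta(7)}{\zeta(8)}\, ,
$$
where $\varphi$ is Euler's function.
\end{proof}

\begin{thebibliography}{GMST24}

\bibitem[Art62]{Art62} M. Artin, \emph{Some numerical criteria for contractability of curves on algebraic surfaces}, Amer. J. Math. 84 (1962), 485--496.

\bibitem[BB66]{BB66} W. L. Baily and A. Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. 84 (1966), 442--528.

\bibitem[BKPS98]{BKPS98} R. E. Borcherds, L. Katzarkov, T. Pantev and N. I. Shepherd-Barron, \emph{Families of K3 surfaces}, J. Algebraic Geom. 7 (1998), 183--193.

\bibitem[BK01]{BKs01} J. H. Bruinier and M. Kuss, \emph{Eisenstein series attached to lattices and modular forms on orthogonal groups}, Manuscripta Math. 106 (2001), 443--459.

\bibitem[BK03]{BKn03} J. H. Bruinier and U. K\"uhn, \emph{Integrals of automorphic Green's functions associated to Heegner divisors}, Int. Math. Res. Not. (2003), no. 31, 1687--1729.

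\bibitem[Cas78]{Cas78} J. W. S. Cassels, \emph{Rational quadratic forms}, Academic Press, 1978.

\bibitem[vdGK05]{vdGK05} G. van der Geer and T. Katsura, \emph{Note on tautological classes of moduli of K3 surfaces}, Mosc. Math. J. 5 (2005), 775--779.

\bibitem[GMST24]{GMST24} S. Grushevsky, G. Mondello, R. Salvati Manni and J. Tsimerman, \emph{Compact subvarieties of the moduli space of complex Abelian varieties}, arXiv:2404.06009.

\bibitem[Huy16]{Huy16} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem[Jou83]{Jou83} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progress in Mathematics 42, Birkh\"auser, 1983.

\bibitem[KS03]{KS03} S. Keel and L. Sadun, \emph{Oort's conjecture for $A_g\otimes\C$}, J. Amer. Math. Soc. 16 (2003), 887--900.

\bibitem[Kud03]{Kud03} S. S. Kudla, \emph{Integrals of Borcherds forms}, Compositio Math. 137 (2003), 293--349.

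\bibitem[Ma17]{Ma17} S. Ma, \emph{Finiteness of $2$-reflective lattices of signature $(2,n)$}, Amer. J. Math. 139 (2017), 513--524.

\bibitem[Mum77]{Mum77} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977), 239--272.

\bibitem[Oha07]{Oha07} H. Ohashi, \emph{On the number of Enriques quotients of a K3 surface}, Publ. Res. Inst. Math. Sci. 43 (2007), 181--200.

\bibitem[Riz06]{Riz06} J. Rizov, \emph{Moduli stacks of polarized K3 surfaces in mixed characteristic}, Serdica Math. J. 32 (2006), 131--178.

\end{thebibliography}

\end{document}
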